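\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\sma}{\wedge}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pp}{\langle p\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\title{A presentation of norm multiplications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $H_\infty$ structure on a ring spectrum, or equivalently a compatible family of norm multiplications on its Borel equivariant spectra, is the same as one cyclic power operation for each prime, subject to the Cartan formula and a single Adem relation. For even Landweber exact spectra we classify these structures by isogenies of the formal group law, and we show that they correspond bijectively to graded Tambara structures on the coefficients.
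\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a ring spectrum, by which we always mean a commutative monoid in the stable homotopy category. As $G$ runs over the finite groups, the rings $E^*(BG)$ are related by restrictions and transfers. Multiplicative transfers, or norms, require more structure on $E$. Angeltveit and Bohmann \cite{AB} isolated a sufficient structure, which they call a \emph{norm multiplication} on a $G$-spectrum, and proved that it makes the homotopy groups into a graded Tambara functor.

This raises two questions. How does one construct a norm multiplication that is not inherited from a strictly commutative one? And does a graded Tambara structure on the homotopy groups always come from a norm multiplication? We study these questions for Borel equivariant spectra, letting $G$ vary. In that setting a norm multiplication is the same as an $H_\infty$ structure in the sense of \cite{BMMS}, which involves a map for every symmetric group and infinitely many relations. We show that for \emph{every} ring spectrum this structure has a finite presentation at each prime. For Landweber exact spectra we then reduce the presentation to algebra and answer the second question in the affirmative.

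The relations that appear have long been known to be necessary. The symmetry form of the Adem relations goes back to Steenrod; see also Bullett--Macdonald \cite{BM} and, for unoriented bordism, Bisson--Joyal \cite{BJ}. McClure showed that compatibility of a \emph{map} with given $H_\infty$ structures can be tested on cyclic groups of prime order \cite[Chapter VIII]{BMMS}. Ando \cite{An} related power operations to isogenies, and Ando, Hopkins and Strickland \cite{AHS} showed that an $H_\infty$ structure on an even periodic spectrum with complete local coefficients and finite height yields descent data for level structures. Converses are known relative to certain bases which are already commutative. An $H_\infty$ algebra over $H\mathbb F_p$ amounts to an algebra with Dyer--Lashof operations (see \cite{La15}). Over Morava $E$-theory, Rezk proved that the ring of additive operations is quadratic \cite{Re12} and that a Frobenius congruence accounts for the remaining operations on torsion free algebras \cite{Re09}. Our results can be regarded as absolute versions of these statements. They need no base, and no completeness, finiteness or height hypothesis.

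\subsection{Statement of results}
Write $C_p=\bZ/p$. For a finite $G$-set $S$ we let $G$ permute the factors of $E^{\sma S}$, and we let it act trivially on $E$.

\begin{defn}\label{d:cyclic}
A \emph{cyclic norm} on $E$ at the prime $p$ is a map $P\colon E^{\sma C_p}\to E$ in the homotopy category of spectra with $C_p$-action, such that
\begin{enumerate}
\item the underlying map of $P$ is the $p$-fold multiplication;
\item $P$ is a unital ring map (the \emph{Cartan formula});
\item $P$ is invariant under the automorphisms of $C_p$.
\end{enumerate}
Let $V=C_p\times C_p$. We say that $P$ satisfies the \emph{Adem relation} if the $V$-map
\[
P_V\colon E^{\sma V}=(E^{\sma C_p})^{\sma C_p}\xrightarrow{P^{\sma C_p}}E^{\sma C_p}\xrightarrow{P}E
\]
is invariant, up to homotopy, under interchanging the two factors of $V$.
\end{defn}

Our first result is proved below as Theorem \ref{t:present2}.

\begin{thm}\label{t:present}
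For any ring spectrum $E$ there are natural bijections between
\begin{enumerate}
\item[(a)] $H_\infty$ structures on $E$ extending its multiplication;
\item[(b)] global norm multiplications on $E$ (Definition \ref{d:global});
\item[(c)] families consisting of one cyclic norm for each prime, each satisfying the Adem relation.
\end{enumerate}
\end{thm}

In particular, there are no relations between different primes and none that involve three or more operations. The proof also produces norm multiplications for individual groups. For example, Borel equivariant $BP$ has one whenever the Sylow $p$-subgroups of $G$ are cyclic (Example \ref{ex:BP}).

Now suppose that $E$ is even and Landweber exact, with formal group law $F$. A \emph{Frobenius isogeny} at $p$ is, roughly, a lift $\psi$ of Frobenius together with an isogeny $F\to\psi_*F$ which kills the universal point of order $p$. It is \emph{commutative} if dividing by two independent points of order $p$ gives the same result in either order. These conditions concern only power series over $E^*$; see Definitions \ref{d:isog} and \ref{d:comm}. The next result is proved as Theorem \ref{t:land2}.

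\begin{thm}\label{t:land}
Let $E$ be an even Landweber exact ring spectrum. Then $H_\infty$ structures on $E$ correspond bijectively to families consisting of one commutative Frobenius isogeny for each prime.
\end{thm}

Finally we obtain a converse to the theorem of Angeltveit and Bohmann. By a \emph{graded Tambara structure} on the coefficients of $E$ we mean a system of norms on the Borel homotopy groups of $E$ which satisfies their relations, commutes with inflation and preserves Euler classes. We ask for it only for abelian groups and complex gradings (Definition \ref{d:tamb}). The following is proved as Theorem \ref{t:conv2}.

\begin{thm}\label{t:conv}
Let $E$ be an even Landweber exact ring spectrum. Then every graded Tambara structure on the coefficients of $E$ is induced by a unique global norm multiplication. In particular, it extends to all finite groups and all real gradings.
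\end{thm}

These are theorems about the homotopy category. They do not produce $E_\infty$ structures, which are strictly stronger in general \cite{No,La15}, and they do not classify norm multiplications on $G$-spectra that are not Borel.

\section{Borel equivariant spectra}

\subsection{Covers and smash products}
All groupoids are finite, and their pullbacks are homotopy pullbacks. For a groupoid $B$, we write $[-,-]_B$ for homotopy classes of maps in the $\infty$-category of functors from $B$ to spectra. The constant functor at $E$ is again denoted $E$. Thus $[Y,E]_{BG}=E^0(Y_{hG})$.

A \emph{cover} is a faithful functor $n\colon B'\to B$. Its homotopy fibers are finite sets, and covers of $BG$ correspond to finite $G$-sets. Smashing over the fibers defines a symmetric monoidal functor $n^\sma_*$ from spectra over $B'$ to spectra over $B$. These functors are compatible with composition and pullback of covers \cite[Appendix A]{HHR}, and we suppress the resulting canonical equivalences.

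\subsection{Global norm multiplications}

\begin{defn}\label{d:global}
A \emph{global norm multiplication} on a ring spectrum $E$ assigns a class $\mu_n\in[n^\sma_*E,E]_B$ to every cover $n\colon B'\to B$, so that
\begin{enumerate}
\item $\mu_{mn}=\mu_m\circ m^\sma_*\mu_n$ for composable covers;
\item the classes $\mu_n$ are stable under pullback along arbitrary functors;
\item for the fold map $\coprod_kB\to B$ with $k\geq0$, the class $\mu_n$ is the $k$-fold multiplication.
\end{enumerate}
\end{defn}

For a map $u\colon X\to E$ over $B'$ we put $N_n(u)=\mu_n\circ n^\sma_*u$. For the cover $BH\to BG$ we write $\mu_H^G$ and $N_H^G$.

Maps of genuine $G$-spectra into $F(EG_+,E)$ depend only on the underlying spectrum with $G$-action. Hence, if we restrict Definition \ref{d:global} to translation groupoids of $G$-sets and to maps of $G$-sets, we obtain a norm multiplication on $F(EG_+,E)$ as defined in \cite{AB}. A global norm multiplication is a family of these which is compatible with all group homomorphisms.

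Recall that an $H_\infty$ structure is an algebra structure over the monad $\mathbb PX=\bigvee_k(X^{\sma k})_{h\Sigma_k}$ on the stable homotopy category.

\begin{lemma}\label{l:Hinfty}
Global norm multiplications on $E$ are in bijection with $H_\infty$ structures extending the multiplication of $E$.
\end{lemma}

\begin{proof}
A cover of degree $k$ is pulled back, in an essentially unique way, from the standard cover of $B\Sigma_k$. So a family satisfying (2) is the same as a map $\xi\colon\mathbb PE\to E$. A composable pair of covers is likewise classified by a functor to the groupoid whose objects are maps of finite sets $S\to T$. The homotopy colimit of $E^{\sma S}$ over that groupoid is $\mathbb P\mathbb PE$, and (1) becomes the associative law for $\xi$. Condition (3) says that $\xi$ is unital and induces the given ring structure.
\end{proof}

\subsection{Stable elements}
We need the following instance of Dress induction \cite{Dr}. The trivial group counts as a group of prime power order.

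\begin{lemma}\label{l:stable}
Let $Y$ be a spectrum with $G$-action. Restriction identifies $[Y,E]_{BG}$ with the set of families $m_Q\in[Y,E]_{BQ}$, indexed by the subgroups of prime power order, which are compatible with restriction and conjugation.
\end{lemma}

\begin{proof}
The groups $[Y,E]_{BH}$ form a Mackey functor, which is a module over the Green functor $[\bS,\bS]_{BH}$. Choose Sylow subgroups $G_p$ and integers $a_p$ with $\sum a_p[G:G_p]=1$. The self-map $\sum a_p\tr_{G_p}^G(1)$ of $\bS$ has underlying degree one, so it is invertible. By Frobenius reciprocity there are classes $c_p\in[\bS,\bS]_{BG_p}$ with $\sum\tr_{G_p}^G(c_p)=1$.

Any $m\in[Y,E]_{BG}$ equals $\sum\tr_{G_p}^G(c_p\res m)$, which proves injectivity. Given a compatible family, put $m=\sum\tr_{G_p}^G(c_pm_{G_p})$. The double coset formula and Frobenius reciprocity give $\res_Qm=\res_Q\big(\sum\tr_{G_p}^Gc_p\big)\,m_Q=m_Q$.
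\end{proof}

\section{Generators and relations}

\subsection{Covers of degree $p$}
Fix a prime $p$ and a cyclic norm $P$ at $p$. A \emph{$p$-groupoid} is a groupoid whose automorphism groups are $p$-groups.

\begin{lemma}\label{l:degp}
There are unique classes $\mu_n$, defined for covers of degree $p$ of $p$-groupoids, which are stable under pullback and equal to $P$ for the cover $*\to BC_p$. For a fold map, $\mu_n$ is the multiplication.
\end{lemma}

\begin{proof}
Let a $p$-group $G$ act on a set $S$ with $p$ elements. Choose a bijection $S\cong C_p$ under which $G$ acts by translations, and pull $P$ back along the resulting homomorphism $G\to C_p$. We check that the bijection does not matter. If $G$ acts trivially, the result is the multiplication, which is invariant under all permutations. Otherwise two bijections differ by a permutation that normalizes the translations, that is, by an affine map. The class $P$ is invariant under translations, because an element of a group acts trivially on its homotopy orbits. It is invariant under linear maps by assumption. Stability under pullback follows from this independence of choices.
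\end{proof}

\subsection{Covers of $p$-groupoids}

\begin{prop}\label{p:pgroups}
If $P$ satisfies the Adem relation, there is a unique family of classes $\mu_n$, defined for all covers of $p$-groupoids, which satisfies the conditions of Definition \ref{d:global} and extends $P$. Without the Adem relation, the same holds for groupoids whose automorphism groups are cyclic $p$-groups.
\end{prop}

\begin{proof}
It is enough to work over a connected base $BG$. Each step of the following construction is forced by the axioms, which gives uniqueness.

First consider $BH\to BG$. Choose a chain $H=H_0<\dots<H_k=G$ in which every index is $p$. Composing the classes of Lemma \ref{l:degp} gives a class $\mu_H^G$. We show by induction on $[G:H]$ that it does not depend on the chain. Take two chains, with penultimate terms $M$ and $M'$. If $M=M'$, as is always the case for cyclic $G$, the inductive hypothesis applies. Otherwise put $K=M\cap M'$. Since $M$ and $M'$ are normal in $G$, we have
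\[
G/K\cong G/M\times G/M'\cong V.
\]
By the inductive hypothesis for $M$ and for $M'$, we may assume that both chains pass through $K$ and coincide below $K$. It remains to compare $K<M<G$ with $K<M'<G$. These two towers of covers are pulled back along $G\to V$ from the towers defined by the two factors of $V$. By Lemma \ref{l:degp} the corresponding classes are the pullbacks of $P_V$ and of its image under the interchange. They agree by the Adem relation.

Next, for a $G$-set $S=\coprod G/H_i$, let $\mu_S$ be the product of the classes $\mu_{H_i}^G$. An equivalence of covers carries chains to chains, so this is independent of base points. It is independent of the order of the orbits because $E$ is commutative. Condition (3) holds by construction.

Each $\mu_H^G$ is a ring map, by the Cartan formula and because pullbacks and indexed smash products are symmetric monoidal. Hence $N_H^G$ preserves products, including the empty one. Consider a map of $G$-sets $S\to T$, where $T=\coprod G/H_i$ and the fiber over $eH_i$ is $\coprod_jH_i/K_{ij}$. The composite in condition (1) is
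\[
\prod_iN_{H_i}^G\Big(\prod_j\mu_{K_{ij}}^{H_i}\Big)=\prod_{i,j}N_{H_i}^G\big(\mu_{K_{ij}}^{H_i}\big)=\prod_{i,j}\mu_{K_{ij}}^G=\mu_S,
\]
where the second equality comes from concatenating chains. This proves (1).

Finally, call a cover elementary if over each component of its base it is a fold map or has degree $p$. Pullbacks of elementary covers are elementary, and (2) holds for them by Lemma \ref{l:degp}. Every cover is a composite of elementary ones. So (2) holds in general, by (1) applied before and after pulling back.
\end{proof}

\subsection{Arbitrary covers}
We can now prove Theorem \ref{t:present}.

\begin{thm}\label{t:present2}
For any ring spectrum $E$, there are natural bijections between $H_\infty$ structures extending the multiplication, global norm multiplications, and families of cyclic norms, one for each prime, satisfying the Adem relation.
\end{thm}

\begin{proof}
The first bijection is Lemma \ref{l:Hinfty}. Given a global norm multiplication, put $P=\mu_e^{C_p}$. Pulling back along $*\to BC_p$ and along automorphisms of $C_p$ gives conditions (1) and (3) of Definition \ref{d:cyclic}. For $k=0,2$ the cover $\coprod_k*\to BC_p$ factors both through $*$ and through $\coprod_kBC_p$, and this gives the Cartan formula. The Adem relation holds because $P_V=\mu_e^V$.

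Conversely, suppose the cyclic norms are given, and let $S$ be a finite $G$-set. Proposition \ref{p:pgroups} provides a class in $[E^{\sma S},E]_{BQ}$ for each subgroup $Q$ of prime power order. For trivial $Q$ this is the multiplication, whichever prime is used. The classes are compatible with restriction and conjugation, so by Lemma \ref{l:stable} they come from a unique $\mu_S\in[E^{\sma S},E]_{BG}$.

By the same lemma, each condition of Definition \ref{d:global} may be checked after restricting the base to a subgroup of prime power order. A cover of a $p$-groupoid is a $p$-groupoid, and the image of a $p$-group is a $p$-group. So the restricted conditions hold by Proposition \ref{p:pgroups}. The uniqueness statements in that proposition and in Lemma \ref{l:stable} show that the two constructions are mutually inverse.
\end{proof}

The same argument, applied only to subgroups of a fixed group, proves the following.

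\begin{cor}\label{c:single}
Suppose that $E$ has a cyclic norm at each prime $p$, which satisfies the Adem relation whenever the Sylow $p$-subgroups of $G$ are not cyclic. Then $F(EG_+,E)$ has a norm multiplication.
\end{cor}

\begin{example}\label{ex:BP}
Let $i\colon E\to E'$ and $r\colon E'\to E$ be ring maps with $ri=1$. If $P'$ is a cyclic norm on $E'$, then $r\circ P'\circ i^{\sma C_p}$ is one on $E$. Since $BP$ is a ring retract of $MU_{(p)}$, the $G$-spectrum $F(EG_+,BP)$ has a norm multiplication whenever $G$ has cyclic Sylow $p$-subgroups. (At a prime $q\neq p$ the Adem relation is automatic, because restriction to the trivial group is injective.) This $G$-spectrum is not equivalent to a commutative ring $G$-spectrum, since $BP$ is not $E_\infty$ \cite{La18,Se}.
\end{example}

\section{Landweber exact spectra}

From now on $R=E^*$ is concentrated in even degrees. We fix a complex orientation $y\in E^2(\CP^\infty)$ with formal group law $F$. We assume that $E$ is Landweber exact: for every prime $q$ and every $n\geq0$, the element $v_n$ acts injectively on $R/I_n$, where $v_0=q$ and $I_n=(v_0,\dots,v_{n-1})$. Then $E^*X=R\otimes_{MU^*}MU^*X$ for finite $X$ \cite{Lan}. Power series rings and completions are taken in the graded sense.

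\subsection{Abelian groups}
The following is well known. We include the proof because $R$ need not be Noetherian.

\begin{lemma}\label{l:abelian}
If $C=\prod\bZ/m_i$, then $E^*(BC)=R[[x_1,x_2,\dots]]/([m_i](x_i))$, with one variable for each factor. This ring is even and torsion free.
\end{lemma}

\begin{proof}
The series $[m](x)$ is a nonzerodivisor on each $R/I_n[[x]]$. Indeed, its leading coefficient is $m$ if $n=0$, and otherwise it is a unit times a power of $v_n$. The Gysin sequence therefore gives $E^*(B\bZ/m)=R[[x]]/[m](x)$. If $v_na=[m](x)b$ in $R/I_n[[x]]$, then reducing modulo $v_n$ shows that $v_n$ divides $b$, and so $[m](x)$ divides $a$. Thus $F(B\bZ/m_+,E)$ is again even and Landweber exact, and we conclude by induction.
\end{proof}

Fix a prime $p$ and write $[p](x)=x\pp(x)$. In $E^*(BC_p)$ we have $\tr(1)=\pp(x)$ \cite{Qu}. Put
\[
A=R[[x]]/\pp(x),\qquad f(y)=\prod_{i=0}^{p-1}\big(y+_F[i](x)\big)\in A[[y]].
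\]
The constant term of $\pp(x)$ is $p$, a nonzerodivisor in $R$. It follows that $A$ is $x$-adically complete, that $x$ is a nonzerodivisor in $A$, and that $A/x=R/p$. It also follows that
\begin{equation}\label{e:fiber}
E^*(BC_p)=R\times_{R/p}A.
\end{equation}
For $0<i<p$ the element $[i](x)$ is a unit multiple of $x$ in $A$. In particular $f'(0)$ is a nonzerodivisor.

Let $x,x'$ be the Euler classes of the two projections $V\to C_p$. Let $e$ be the product of the Euler classes $[i](x)+_F[j](x')$ of all nontrivial characters of $V$, and put
\[
\Phi=E^*(BV)[e^{-1}]=\big(R[[x,x']]/([p](x),[p](x'))\big)[e^{-1}].
\]

\subsection{Extended powers}
For a finite $G$-set $S$, write $D_SX=(X^{\sma S})_{hG}$, and let $U$ be the Thom class of the representation $\mathbb C[S]$. A class $\mu\in[E^{\sma S},E]_{BG}$ defines an operation
\[
\mu\colon E^{2k}(X)\to E^{2k|S|}(D_SX).
\]
For $k=0$ it sends $u$ to $\mu\circ u^{\sma S}$. In general we write $u=\iota^k\sma u_0$, where $\iota\in E^2(\bS^2)$ is the suspension class and $u_0$ has degree zero, and we put $\mu(u)=U^k\mu(u_0)$. If $\mu$ is a ring map, the operation preserves external products. For a space $Y$ we write $\Delta\mu(u)\in E^*(BG\times Y)$ for the pullback along the diagonal.

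Applied to the commutative ring spectrum $MU$, this gives the operations $\mu^{MU}_S$ of tom Dieck and Quillen \cite{tD,Qu}. For these, $\Delta\mu_S^{MU}(y)$ is the Euler class of $\mathbb C[S]\otimes L$, where $L$ is the universal line bundle. For $S=G=C_p$ it is $f(y)$.

Let $\cE$ be the homotopy category of finite spectra with only even cells. For $X\in\cE$, choose a homogeneous basis $(b_i)_{i\in I}$ of $MU^*X$. A function $\phi\colon S\to I$ with stabilizer $G_\phi$ defines a class $b_\phi=\prod_i\mu^{MU}_{\phi^{-1}(i)}(b_i)$ on $(X^{\sma S})_{hG_\phi}$. We use the same names for the images of these classes in $E$-cohomology.

\begin{lemma}\label{l:basis}
The map
\[
\bigoplus_{[\phi]\in I^S/G}E^*(BG_\phi)\to E^*(D_SX),\qquad(c_\phi)\mapsto\sum\tr_{G_\phi}^G(c_\phi b_\phi),
\]
is an isomorphism. If $G$ is abelian, then $E^*(D_SX)$ is even and torsion free.
\end{lemma}

\begin{proof}
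Multiplication by $b_\phi$ is a $G_\phi$-map from an even suspension of $E$ to $F(X^{\sma S},E)$. Induce these maps up to $G$ and add them. The sum is an underlying equivalence by the K\"unneth theorem. Now take homotopy fixed points and use Lemma \ref{l:abelian}.
\end{proof}

The next lemma is a nonlinear version of the vanishing of phantom maps in \cite[\S2.1]{HS}.

\begin{lemma}\label{l:limit}
If $G$ is abelian, then $[E^{\sma S},E]_{BG}$ is in bijection with the set of natural transformations $E^0(X)\to E^0(D_SX)$ of set-valued functors on $\cE$.
\end{lemma}

\begin{proof}
A map from a finite spectrum to $E$ is an $R$-linear combination of cobordism classes of even degree. It therefore factors through a finite wedge of even suspensions of skeleta of $MU$. So the finite even spectra over $E$ are cofinal among all finite spectra over $E$, and $E$ is the homotopy colimit of a directed system $(X_j)$ of finite even spectra. Put $M^t(X)=E^t(D_SX)$. By the Yoneda lemma, the set of natural transformations is $\lim_jM^0(X_j)$.

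Since $D_S$ preserves filtered colimits, there is a spectral sequence from $\lim^s_jM^t(X_j)$ to $E^{s+t}(D_SE)$. We claim that it vanishes for $s\geq2$. The standard complex computing $\lim^s$ comes from a projective resolution of the presheaf $W=\colim_j\bZ[\cE(-,X_j)]$, so $\lim^s_jM^t(X_j)=\Ext^s(W,M^t)$. The presheaf $W$ is flat, and $\cE$ is essentially countable. Hence $W$ has projective dimension at most one, just as for countable rings \cite{Si}. (It is a continuous well-ordered union of pure subobjects with countable flat quotients. Each quotient is a sequential colimit of projectives, and Auslander's lemma applies.) This proves the claim.

We are left with a Milnor sequence. Its $\lim^1$ term vanishes because $M^{-1}=0$ by Lemma \ref{l:basis}.
\end{proof}

\subsection{Additive operations}
Consider the two functors
\[
T_1(X)=E^*(D_{C_p}X)/(\text{image of }\tr),\qquad T_2(X)=E^*(D_VX)[e^{-1}]
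\]
on $\cE$, where $C_p$ and $V$ act on themselves by translation. A transfer from a proper subgroup of $V$ is killed by $e$. So by Lemma \ref{l:basis}, $T_1(X)$ is free over $A$ on the classes $\mu^{MU}_{C_p}(b_i)$, and $T_2(X)$ is free over $\Phi$ on the classes $\mu^{MU}_V(b_i)$.

By an \emph{additive operation} we mean a natural transformation $E^*(X)\to T_r(X)$ which preserves sums and external products and sends $\iota^k$ to $U^k$. A ring map $E^{\sma G}\to E$ with $G=C_p$ or $G=V$ gives one. Indeed, all but two summands of $(X\vee X)^{\sma G}$ are induced from proper subgroups, so the cross terms of a sum are transfers.

\begin{lemma}\label{l:determined}
An additive operation $\tau$ is determined by its values on $R$ and by the classes $\Delta\tau(y)$ for $y\in E^2(\CP^n)$.
\end{lemma}

\begin{proof}
The diagonal sends the basis element of $T_r(\CP^n_+)$ corresponding to $y^i$ to a polynomial in $y$ with lowest term $f'(0)^iy^i$ if $r=1$, and $e^iy^i$ if $r=2$. So it is injective, and $\tau(y)$ is determined.

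The module $E^*X$ is generated over $R$ by cobordism classes. Each of these is pulled back from an even suspension of the Thom class of the tautological bundle over a finite Grassmannian. After pulling back to the flag bundle, this Thom class comes from a product of classes $y$. The pullback is split injective on $MU$-cohomology, so it carries a basis to part of a basis. It is therefore injective on $T_r$.
\end{proof}

\section{Norms and isogenies}

\subsection{Frobenius isogenies}

\begin{defn}\label{d:isog}
A \emph{Frobenius isogeny} at $p$ consists of a ring homomorphism $\psi\colon R\to A$ which multiplies degrees by $p$, and a homomorphism $g\colon F\to\psi_*F$ of formal group laws over $A$ with $g(y)$ homogeneous of degree $2p$, such that
\begin{enumerate}
\item $g(x)=0$ and $g'(0)=f'(0)$;
\item $\psi(a)\equiv a^p$ and $g(y)\equiv y^p$ modulo $x$;
\item $\psi$ and $g$ are invariant under the automorphisms $x\mapsto[i](x)$ of $A$, for $0<i<p$.
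\end{enumerate}
\end{defn}

The next lemma is a version of Lubin's construction of quotients \cite{Lu}.

\begin{lemma}\label{l:descent}
A series $h\in A[[y]]$ with $h(y+_Fx)=h(y)$ is a power series in $f(y)$, in a unique way.
\end{lemma}

\begin{proof}
Since $f\equiv y^p$ modulo $x$, and $A$ is $x$-adically complete and has no $x$-torsion, we can write uniquely $h=\sum_{j<p}h_j(f)y^j$. The series $f$ is itself invariant under $y\mapsto y+_Fx$. So the polynomial $\sum_{j<p}h_j(f)t^j-h$ in $t$ has the $p$ roots $y+_F[i](x)$. Their differences are unit multiples of $x$, so their Vandermonde determinant is a nonzerodivisor. The polynomial is therefore zero, and $h=h_0(f)$.
\end{proof}

\begin{prop}\label{p:cyclic}
Cyclic norms at $p$ are in bijection with Frobenius isogenies at $p$. The bijection is given by $\psi(a)=P(a)$ and $g(y)=\Delta P(y)$, both taken modulo transfers.
\end{prop}

\begin{proof}
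The assignment is equivariant for the automorphisms of $C_p$, since $U$ is invariant. So it suffices to prove the statement with condition (3) omitted from both definitions.

Given $P$, the operation $\Delta P$ on $(\CP^\infty)^r$ induces a ring map $R[[y_1,\dots,y_r]]\to A[[y_1,\dots,y_r]]$. It sends $y_i$ to $g(y_i)$, a multiple of $y_i$, so it is continuous. Naturality for the multiplication of $\CP^\infty$ shows that $g$ is a homomorphism $F\to\psi_*F$. On the diagonal, $P$ sends the Thom class of $L$ to some multiple $c(y)$ of the Thom class of $\mathbb C[C_p]\otimes L$, and $c(0)=1$ because $P(\iota)=U$. Hence $g=cf$, which gives (1). Restriction to the trivial group gives (2).

By Lemma \ref{l:basis} and \eqref{e:fiber}, a class in $E^*(D_{C_p}X)$ is the same as a pair
\begin{equation}\label{e:pair}
w\in E^*(X^{\sma p})^{C_p},\qquad\sum t_i\,\mu^{MU}_{C_p}(b_i)\in T_1(X),
\end{equation}
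such that $t_i$ and the coefficient of $b_i^{\sma p}$ in $w$ agree in $R/p$. For the class $P(u)$ we have $w=u^{\sma p}$. So Lemmas \ref{l:determined} and \ref{l:limit} show that $(\psi,g)$ determines $P$.

Now let $(\psi,g)$ be given. The operation $\mu^{MU}_{C_p}$ induces a ring map $\Psi\colon MU^*\to A$ and a natural multiplicative isomorphism
\[
A\otimes_\Psi MU^*X\cong T_1(X).
\]
Let $F'$ be the formal group law classified by $\Psi$. By the second paragraph, applied to $MU$, the series $f$ is a homomorphism $F\to F'$. Since $g(x)=0$, Lemma \ref{l:descent} gives $g=\theta\circ f$. Substituting $f$ into power series is injective, so $\theta$ is a homomorphism $F'\to\psi_*F$. It is a strict isomorphism by (1), and it is the identity modulo $x$ by (2).

Recall that $MU_*MU$ corepresents strict isomorphisms \cite[Theorem 4.1.11]{Ra}. The coaction on $MU^*X$ therefore turns $\theta$ into a natural multiplicative isomorphism
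\[
A\otimes_{\psi}MU^*X\cong A\otimes_\Psi MU^*X.
\]
It commutes with suspension, sends $y$ to $\theta(y)$, and is the identity modulo $x$. Composing with $\psi$ gives an additive operation $\tau\colon E^*X\to T_1(X)$ with $\tau(a)=\psi(a)$ and $\Delta\tau(y)=g(y)$. For $u=\sum a_ib_i$ we have
\[
\tau(u)\equiv\sum a_i^p\,\mu^{MU}_{C_p}(b_i)\pmod x.
\]
So $(u^{\sma p},\tau(u))$ is a pair as in \eqref{e:pair}, and it defines a class $P(u)$. This class is natural, unital and multiplicative in $u$, because both entries of the pair are. By Lemma \ref{l:limit} it comes from a map $P\colon E^{\sma C_p}\to E$. The same lemma, applied to the trivial group and to the $C_p$-set $C_p\amalg C_p$, shows that $P$ extends the multiplication and satisfies the Cartan formula.
\end{proof}

\subsection{Composing two isogenies}
Let $(\psi,g)$ be a Frobenius isogeny. Consider the ring map $R[[x]]\to A[[x']]\to\Phi$ which is $\psi$ on coefficients and sends $x$ to $g(x')$. It sends $[p](x)$ to $g([p](x'))=0$. It sends $x$ to a unit, because $g$ is a unit multiple of $f$. So it induces a map $\tilde\psi\colon A\to\Phi$. We put
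\[
\psi_2=\tilde\psi\circ\psi\colon R\to\Phi,\qquad g_2=(\tilde\psi_*g)\circ g\in\Phi[[y]],\qquad d=g_2'(0)\in\Phi^\times.
\]
Thus $g_2\colon F\to(\psi_2)_*F$ divides first by $x$ and then by the image of $x'$. The grading lets us rescale it so that its derivative is one.

\begin{defn}\label{d:comm}
A Frobenius isogeny is \emph{commutative} if the series $d^{-1}g_2(y)$, and the elements $d^{-k}\psi_2(a)$ for $a\in R^{2k}$, are invariant under interchanging $x$ and $x'$.
\end{defn}

\begin{prop}\label{p:adem}
A cyclic norm satisfies the Adem relation if and only if its Frobenius isogeny is commutative.
\end{prop}

\begin{proof}
Let $\sigma$ denote the interchange. By Lemma \ref{l:limit}, the Adem relation says that $z=P_V(u)-\sigma P_V(u)$ vanishes for all $X\in\cE$ and $u\in E^*X$. By the cyclic case of Proposition \ref{p:pgroups}, $z$ lies in the ideal of classes which restrict to zero on every proper subgroup of $V$.

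Let $t$ be the Euler class of a nontrivial character of $V$. Then $\pp(t)$ is a transfer from the kernel of the character, so it kills this ideal. A class in the ideal which is killed by $t$ is therefore killed by $p$, and it vanishes by Lemma \ref{l:basis}. Consequently $z=0$ if and only if $z$ vanishes in $T_2(X)$. By Lemma \ref{l:determined}, the Adem relation is thus equivalent to the invariance under $\sigma$ of $P_V(a)\in\Phi$ for all $a\in R$ and of $\Delta P_V(y)\in\Phi[[y]]$.

It remains to compute these classes. Every class on $BC_p\times\CP^\infty$ is pulled back from $\CP^\infty\times\CP^\infty$. So the description of $\Delta P$ in the proof of Proposition \ref{p:cyclic} shows that applying the graded operation $P$ twice sends $a$ to $\psi_2(a)$ and $y$ to $g_2(y)$. This iterate agrees with $P_V$ in degree zero, and it sends $\iota$ to $\lambda U$ for some unit $\lambda\in E^0(BV)$. It therefore equals $\lambda^kP_V$ in degree $2k$. Restricting $y$ to $\CP^1$ gives $\lambda e=d$. Hence
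\begin{equation}\label{e:PV}
P_V(a)=e^kd^{-k}\psi_2(a)\quad\text{for }a\in R^{2k},\qquad\Delta P_V(y)=ed^{-1}g_2(y).
\end{equation}
Since $e$ is invariant under $\sigma$, the proposition follows.
\end{proof}

This completes the ingredients for Theorem \ref{t:land}.

\begin{thm}\label{t:land2}
For an even Landweber exact ring spectrum $E$, the $H_\infty$ structures on $E$ correspond bijectively to families of commutative Frobenius isogenies, one for each prime.
\end{thm}

\begin{proof}
Combine Theorem \ref{t:present2} with Propositions \ref{p:cyclic} and \ref{p:adem}.
\end{proof}

\begin{example}
Suppose that $v_1$ is a unit in $R/p$. By Lemma \ref{l:descent} we have $[p](y)=f(y)h(f(y))$ over $A$, and $h(0)\equiv v_1$ modulo $x$, so $h$ is a unit. Then $f(x')$ is both zero and invertible in $\Phi$. Thus $\Phi=0$, and at height one every Frobenius isogeny is commutative.
\end{example}

\section{Graded Tambara functors}

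\subsection{Tambara structures on the coefficients}
For a finite abelian group $G$ and a virtual complex representation $\alpha$, put $\pi^G_\alpha=[\bS^\alpha,E]_{BG}$. Automorphism groups of complex representations are connected, so these groups form a commutative ring graded by the complex representation ring. We write integers for trivial complex representations, so that $\pi^G_{-k}=E^{2k}(BG)$. A representation $W$ has an Euler class $a_W\in\pi^G_{-W}$, given by the inclusion $\bS^0\to\bS^W$. It also has an invertible Thom class $u_W\in\pi^G_{W-\dim W}$.

\begin{defn}\label{d:tamb}
A \emph{graded Tambara structure} on the coefficients of $E$ consists of functions $N_H^G\colon\pi^H_\alpha\to\pi^G_{\Ind\alpha}$, for finite abelian groups $H\leq G$, such that
\begin{enumerate}
\item the relations of a graded Tambara functor \cite{AB} hold: the norms are unital, multiplicative and functorial, and they satisfy the double coset formula and the distributive law for sums and transfers;
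\item the norms commute with restriction along surjective homomorphisms;
\item $N_H^G(a_W)=a_{\Ind W}$.
\end{enumerate}
\end{defn}

A global norm multiplication induces such a structure. Condition (1) is \cite[Theorem 1.4]{AB}, condition (2) is stability under pullback, and condition (3) holds because $\mu_H^G$ is unital.

\subsection{Total norms}
Let $\rho=\mathbb C[C_p]$. By a \emph{total norm} at $p$ we mean a family of functions
\[
N\colon\pi^C_\alpha\to\pi^{C_p\times C}_{\rho\otimes\alpha},
\]
natural in the finite abelian group $C$, with the following properties. It is unital and multiplicative, it is additive modulo transfers from $C$, it restricts on $C$ to the $p$th power, it is invariant under automorphisms of $C_p$, and it preserves Euler classes. A graded Tambara structure has a total norm $N_C^{C_p\times C}$. A cyclic norm also induces one, whether or not it satisfies the Adem relation.

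\begin{lemma}\label{l:total}
Every total norm is induced by a unique cyclic norm.
\end{lemma}

\begin{proof}
We show that a total norm determines a Frobenius isogeny, which for the total norm of $P$ is the isogeny of $P$, and that it is in turn determined by this isogeny. The lemma then follows from Proposition \ref{p:cyclic}.

Take $C=(\bZ/p^m)^r\subset(S^1)^r$. The function $h\mapsto u_\rho^kN(h)$ on $E^{2k}(BC)$, taken modulo transfers, defines ring maps
\[
R[[y_1,\dots,y_r]]\to A[[y_1,\dots,y_r]]/([p^m](y_1),\dots,[p^m](y_r))
\]
which are compatible as $m$ varies. The ring $A[[y_1,\dots,y_r]]$ is complete with respect to $J=(x,y_1,\dots,y_r)$. Since $p\in J$, we have $[p^{m+1}](y_i)\in[p^m](y_i)J$. It follows that this ring is the inverse limit of the displayed quotients. We obtain a ring map
\[
\overline N\colon R[[y_1,\dots,y_r]]\to A[[y_1,\dots,y_r]].
\]
Let $\psi$ be its restriction to $R$, and for $r=1$ put $g=\overline N(y)$.

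Let $L$ be the standard character of $\bZ/p^m$. Then $y=a_Lu_L$ and $N(a_L)=a_{\rho\otimes L}$. Hence $g=cf$, where $c$ is the limit of the classes $N(u_L)u_\rho u_{\rho\otimes L}^{-1}$. Taking $m=0$ shows that $c(0)=1$. This gives condition (1) of Definition \ref{d:isog}, and it shows that $\overline N$ is continuous. Naturality for the multiplication of $\bZ/p^m$ now shows that $g$ is a homomorphism $F\to\psi_*F$. Conditions (2) and (3) are immediate from the definition of a total norm. If $N$ is induced by $P$, this is by construction the isogeny of $P$.

Conversely, $(\psi,g)$ determines $\overline N$ by continuity, and it determines $c$ because $f$ is a nonzerodivisor. Every class in $\pi^C_\alpha$ is a product of a class in $E^*(BC)$ with Thom classes of characters and their inverses. So $N$ is determined modulo transfers for $C=(\bZ/p^m)^r$. Its restriction to $C$ is also known. Restriction to $C$ is injective on transfers, since $\res\circ\tr=p$ and $E^*(BC)$ is torsion free. Thus $N$ is determined for these groups.

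Any abelian $p$-group embeds in some $(\bZ/p^m)^r$. Characters extend, so by Lemma \ref{l:abelian} every class extends too, and $N$ is determined for all abelian $p$-groups. For general $C$, each Sylow subgroup of $C_p\times C$ either lies in $C$ or is the product of $C_p$ with the Sylow $p$-subgroup of $C$. We conclude by Lemma \ref{l:stable}.
\end{proof}

\subsection{Realization}
We finish with the proof of Theorem \ref{t:conv}.

\begin{thm}\label{t:conv2}
For an even Landweber exact ring spectrum $E$, every graded Tambara structure on the coefficients is induced by a unique global norm multiplication.
\end{thm}

\begin{proof}
By Lemma \ref{l:total}, the total norm at each prime $p$ is induced by a unique cyclic norm $P$. Together with Theorem \ref{t:present2} this proves uniqueness.

We next check that $P$ satisfies the Adem relation. For $h\in E^{2k}(BC)$, the class $\Delta P_V(h)$ is obtained by applying the total norm twice and multiplying by $u_{\mathbb C[V]}^k$. By transitivity it equals $u_{\mathbb C[V]}^kN_C^{V\times C}(h)$, which is invariant under the interchange $\sigma$. For trivial $C$ this says that $P_V(a)$ is invariant for all $a\in R$. For $C=\bZ/p^m$ it says that
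\[
\delta(y)=\Delta P_V(y)-\sigma\Delta P_V(y)\in E^*(BV)[[y]]
\]
is divisible by $[p^m](y)$. Since $[p^m](y)\in(p,y)^{m+1}$, every coefficient of $\delta$ is divisible by all powers of $p$.

These coefficients restrict to zero on the trivial group, so they lie in the summand $\widetilde E^*(BV)$. That summand is torsion free, so an element divisible by all powers of $p$ defines a homomorphism to it from $\bZ[1/p]$. But $\Sigma^\infty BV$ vanishes when $p$ is inverted, so $F(\Sigma^\infty BV,E)$ is $p$-complete, and its homotopy groups admit no nonzero homomorphism from $\bZ[1/p]$. Hence $\delta=0$. By \eqref{e:PV} and Proposition \ref{p:adem}, the Adem relation holds.

Theorem \ref{t:present2} now gives a global norm multiplication. Its graded Tambara structure has the same total norms as the given one, and it remains to see that the total norms determine all norms. By transitivity we need only consider a subgroup $H\leq G$ of prime index $p$. Let $q\colon G\to C_p$ have kernel $H$. Any $h\in\pi^H_\alpha$ is the restriction of some $\tilde h\in\pi^G_{\tilde\alpha}$. The double coset formula for the embedding $(q,1)\colon G\to C_p\times G$ gives
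\[
N_H^G(h)=(q,1)^*N_G^{C_p\times G}(\tilde h),
\]
and the right hand side depends only on the total norm.
\end{proof}

\end{document}
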